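\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\emp}{\widehat{\pi}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Exact asymptotics of best subset selection\\[2pt] and nonconvex least squares}

\medskip
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
Least squares over all supports of a given size is the basic benchmark for sparsity recovery. Under Gaussian measurements and linear sparsity, the errors of convex procedures such as the Lasso are known exactly, because Gordon's inequality is tight for convex problems. For the benchmark itself, only bounds and replica predictions have been available. We prove a form of Gordon's inequality that is tight without convexity. The Gaussian width is replaced by a family of martingale widths, indexed by a nondecreasing function. The resulting lower bound on $\min_{v\in T}\|Gv\|$ holds for every subset $T$ of a sphere, and it is asymptotically an equality for all Cartesian powers. From this we obtain the smallest residual attainable by an estimate that has any prescribed joint empirical law with the signal. The consequences include an exact variational description of best subset selection and of least squares with nonconvex penalties, and the limit of the lower restricted isometry constant of a Gaussian matrix. We also show that the replica-symmetric prediction for the best subset residual is strictly too small at every positive noise level.
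\end{abstract}

\section{Introduction}

Consider $n$ noisy linear measurements of a vector $\beta^*\in\R^p$ with few non-zero entries. The most direct way to estimate its support is to fit every set of $s$ columns by least squares and keep the best fit. This procedure is known as best subset selection. Wainwright~\cite{Wai} analyzed it for Gaussian measurements, in order to have a benchmark against which tractable methods could be judged. He singled out linear sparsity, with $s$ and $n$ proportional to $p$, as the regime where the comparison is most interesting.

One side of this comparison is now understood in great detail. In the proportional regime, the residual, the squared error and the selection errors of the Lasso have explicit limits. A general explanation is Gordon's inequality~\cite{Gor}. If $G$ is a standard Gaussian matrix with $n$ rows and $T$ lies on a sphere of radius $R$, then
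\begin{equation}\label{EqGordon}
\E\min_{v\in T}\|Gv\|\;\ge\;R\sqrt{n-1}-w(T),
\end{equation}
where $w(T)$ is the Gaussian width. For convex problems, duality shows that bounds of this kind are asymptotically tight. The set of sparse vectors is not convex, and so this method does not determine the performance of the benchmark.

In this paper we find the correction to~\eqref{EqGordon} that makes it tight for nonconvex problems. We use it to describe the whole landscape of the least squares criterion, and in particular the global optimum of best subset selection.

Section~\ref{SecPast} sets up the problem and reviews earlier work, and Section~\ref{SecMain} states the results. The proofs occupy Section~\ref{SecAnalysis}, with supporting lemmas in the appendices. Section~\ref{SecConc} lists some open questions.

\subsection{Problem formulation and past work}\label{SecPast}

\paragraph{Observation model:}
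We observe
\begin{equation}\label{EqModel}
Y=X\beta^*+W,
\end{equation}
where $X\in\R^{n\times p}$ has independent $N(0,1/p)$ entries and $W\sim N(0,\sigma^2I_n)$ is independent of $X$. We let $p\to\infty$ with $n/p\to\alpha\in(0,\infty)$. The vectors $\beta^*$ are deterministic, and the empirical law of their entries converges to a law $P$ in the quadratic Wasserstein distance $\mathsf W_2$. The best subset estimate is
\begin{equation}\label{EqBSS}
\widehat\beta\in\arg\min\{\|Y-Xb\|:\ \|b\|_0\le s\}.
\end{equation}

\paragraph{Error metrics:}
We describe an estimate $b\in\R^p$ by the joint empirical law
\[
\emp(b)=\frac1p\sum_{i=1}^p\delta_{(\beta_i^*,b_i)} .
\]
This law determines the squared error and the numbers of missed and falsely selected coordinates. Let $\Pi$ be the set of laws of pairs $(\beta,b)\in\R^2$ with finite second moments and $\beta\sim P$. For $\pi\in\Pi$, put $r(\pi)^2=\sigma^2+\E_\pi(b-\beta)^2$.

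\paragraph{Past work:}
Reeves and Gastpar~\cite{RG} bounded the selection error of~\eqref{EqBSS} under linear sparsity. Exact results are known for convex programs~\cite{BM,Sto13a,ALMT,TOH} and for Bayes-optimal estimation~\cite{RP,BKMMZ}. Neither theory covers~\eqref{EqBSS}.

For nonconvex penalties, Rangan, Fletcher and Goyal~\cite{RFG} derived replica-symmetric predictions. Kabashima, Wadayama and Tanaka~\cite{KWT} found that the replica-symmetric calculation is unstable for the $\ell_0$ penalty, and Bereyhi, M\"uller and Schulz-Baldes~\cite{BMS} computed predictions with broken replica symmetry. These derivations are heuristic. Stojnic improved Gordon's bound by an exponential tilting~\cite{Sto13b}. He later proposed a multi-level version in which the answer is described by stationarity equations~\cite{Sto23}.

The closest rigorous formulas concern binary spins. A recent preprint~\cite{OAI} determines the free energy of orthogonally invariant Ising models with external fields. It thereby covers the minimum of $\|Gv\|$ over the hypercube. Ali et al.~\cite{Hop} treat the Hopfield model, where the same quadratic form has the opposite sign. In regression the coordinates are real, their law depends on the signal, and they obey global constraints. Our results allow an arbitrary set in place of $\{-1,1\}$.

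Our tools come from spin glass theory. We use the interpolation of Guerra~\cite{Gue} in the Poisson form of Franz and Leone~\cite{FL}, the cavity scheme of Aizenman, Sims and Starr~\cite{ASS}, and Panchenko's ultrametricity theorem~\cite{PanU,Pan}. Mourrat~\cite{Mou21} earlier used ultrametricity to prove interpolation bounds for nonconvex models. The widths defined below are a rewriting of the control formula of Auffinger and Chen~\cite{AC}, in the spirit of~\cite{Mou23}. The main new step is to compare a block of new coordinates with a \emph{sphere} of new coordinates, whose effect can be computed by linear algebra.

\subsection{Our contributions}\label{SecMain}

Throughout, $\zeta:[0,1)\to[0,\infty)$ denotes a bounded nondecreasing function. Let $B$ be a standard Brownian motion in $\R^d$ with respect to a filtration $(\mathcal F_t)_{0\le t\le1}$. For an $\mathcal F_1$-measurable random vector $V\in\R^d$, write $V_t=\E[V\mid\mathcal F_t]$ and
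\begin{equation}\label{EqJ}
J_\zeta(V)=\E[V\cdot B_1]-\frac12\int_0^1\zeta(t)\,\E\|V-V_t\|^2\,dt .
\end{equation}
The \emph{martingale width} of a compact set $T\subset\R^d$ is
\[
w_\zeta(T)=\sup\{J_\zeta(V):\ V\in T\text{ almost surely}\},
\]
where the filtered space may also vary. For $\zeta=0$ this is the Gaussian width. In general, the second term of~\eqref{EqJ} charges $V$ for being decided late.

For $a,R>0$, define
\begin{equation*}\end{equation*}\vspace{-3em}
\begin{equation}\label{EqG}
g_\zeta(a,R)=\min_{\ell>0}\Big\{\frac{\ell R^2}{2}+\frac a2\int_0^1\frac{dt}{\ell+\int_0^t\zeta}\Big\},
\end{equation}
so that $g_0(a,R)=R\sqrt a$. For a nonempty compact subset $T$ of the centered sphere of radius $R$, set
\begin{equation}\label{EqD}
D(a,T)=\sup_\zeta\big\{g_\zeta(a,R)-w_\zeta(T)\big\}.
\end{equation}
The letter $G$ always denotes a matrix with independent $N(0,1)$ entries.

\begin{theorem}[Achievability]\label{ThmAch}
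Let $T$ be a compact subset of a centered sphere in $\R^d$. Let $G$ be $n\times md$, where $m\to\infty$ and $n/m\to a>0$. Then
\[
\limsup_{m\to\infty}\frac1m\,\E\min_{v\in T^m}\|Gv\|\le D(a,T).
\]
\end{theorem}
\noindent This is proved in Section~\ref{SecAch} by adding one block of coordinates at a time.

\begin{theorem}[Converse]\label{ThmConv}
For every $C$ there is a sequence $\eps_n\to0$ with the following property. If $d\le Cn$, $G$ is $n\times d$, and $T$ is any compact subset of the centered sphere of radius $R$ in $\R^d$, then
\[
\E\min_{v\in T}\|Gv\|\ge D(n,T)-\eps_nR\sqrt n .
\]
\end{theorem}
\noindent This is proved in Section~\ref{SecConv} by interpolation. Taking $\zeta=0$ recovers~\eqref{EqGordon} to leading order. We will see that $D(n,T^m)=mD(n/m,T)$, so the two theorems together give
\begin{equation}\label{EqExact}
\lim_{m\to\infty}\frac1m\,\E\min_{v\in T^m}\|Gv\|=D(a,T).
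\end{equation}

\paragraph{The least squares landscape:}
For a law $\pi$ on $\R^2$ with finite second moments, let $w_\zeta(\pi)$ be the supremum of $J_\zeta(b)$ in dimension $d=1$, over pairs $(\beta,b)\sim\pi$ such that $\beta$ is $\mathcal F_0$-measurable. Define
\begin{equation}\label{EqRes}
\Res(\pi,r)=\sup_\zeta\big\{g_\zeta(\alpha,r)-w_\zeta(\pi)\big\},
\qquad \Res(\pi)=\Res(\pi,r(\pi)),
\end{equation}
with $g_\zeta(\alpha,0)=0$. These quantities involve only scalar random variables.

\begin{theorem}[Landscape]\label{ThmLand}
Consider the model~\eqref{EqModel} with $\sigma\ge0$.
\begin{enumerate}
\item[(a)] Let $\pi\in\Pi$, and let $c\in\R^p$ be deterministic vectors whose empirical laws converge in $\mathsf W_2$ to the second marginal of $\pi$. Almost surely there are rearrangements $b$ of $c$ such that $\emp(b)\to\pi$ in $\mathsf W_2$ and $\|Y-Xb\|/\sqrt p\to\Res(\pi)$.
\item[(b)] Almost surely, the following holds for all $\pi$, all $r$, and all choices of vectors $b$ along any subsequence. If $\emp(b)\to\pi$ weakly and $r(\emp(b))\to r$, then $\liminf\|Y-Xb\|/\sqrt p\ge\Res(\pi,r)$.
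\end{enumerate}
\end{theorem}
\noindent Thus $\Res(\pi)$ is the smallest residual compatible with the joint law $\pi$. Because part (a) uses only rearrangements, it respects every permutation-invariant penalty or constraint. The proof is in Section~\ref{SecLand}.

\begin{theorem}[Best subset selection]\label{ThmBSS}
Let $\sigma>0$ and $s/p\to\kappa$, where $0<\kappa<\min\{\alpha,1\}$. Let $\Pi_\kappa=\{\pi\in\Pi:\pi(b\ne0)\le\kappa\}$.
\begin{enumerate}
\item[(a)] Almost surely,
\[
\frac{\|Y-X\widehat\beta\|}{\sqrt p}\;\longrightarrow\;\Res_*:=\min_{\pi\in\Pi_\kappa}\Res(\pi)>0,
\]
and the $\mathsf W_2$-distance from $\emp(\widehat\beta)$ to the set of minimizers tends to zero. Every minimizer has $\pi(b\neq0)=\kappa$.
\item[(b)] The replica-symmetric value, obtained by allowing only $\zeta=0$, is strictly smaller:
\[
\Res_{\rm RS}:=\inf_{\pi\in\Pi_\kappa}\big\{\sqrt\alpha\,r(\pi)-w_0(\pi)\big\}<\Res_* .
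\]
\end{enumerate}
\end{theorem}
\noindent The proof is in Section~\ref{SecBSS}. We do not claim that the minimizer is unique. When it is, $\|\widehat\beta-\beta^*\|^2/p\to\E_\pi(b-\beta)^2$. If also $\|\beta^*\|_0/p\to P(\beta\ne0)$, then the fractions of missed and falsely selected coordinates converge to $\pi(\beta\neq0,b=0)$ and $\pi(\beta=0,b\ne0)$. This uses $\pi(b\ne0)=\kappa$, which ensures that no non-zero entries are lost at the origin in the limit.

\paragraph{Other nonconvex problems:}
Theorem~\ref{ThmLand} has two further consequences.

\begin{corollary}\label{CorOther}
The following limits hold almost surely.
\begin{enumerate}
\item[(a)] Let $\rho:\R\to[0,\infty]$ be lower semicontinuous with $\rho(0)=0$. Suppose that $\alpha>1$ or $\liminf_{|b|\to\infty}\rho(b)/b^2>0$. Then
\[
\frac1p\min_b\Big\{\frac12\|Y-Xb\|^2+\sum_i\rho(b_i)\Big\}\to\min_{\pi\in\Pi}\Big\{\frac12\Res(\pi)^2+\E_\pi\rho(b)\Big\}.
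\]
For minimizers $b$ on the left, every weak limit point of $\emp(b)$ is a minimizer on the right.
\item[(b)] If $s/p\to\kappa\in(0,1)$, then
\[
\min_{\|b\|_0\le s,\ \|b\|=1}\|Xb\|\to\min\big\{\Res(\pi,1):\ \pi(\beta=0)=1,\ \pi(b\ne0)\le\kappa,\ \E_\pi b^2\le1\big\}.
\]
\end{enumerate}
\end{corollary}
\noindent Part (a) covers the $\ell_0$, $\ell_q$, SCAD and MCP penalties, with a box constraint or a ridge term added when $\alpha\le1$. Part (b) determines the lower restricted isometry constant of a Gaussian matrix, for which bounds were given in~\cite{BCT}.

\section{Analysis}\label{SecAnalysis}

We first collect the tools, and then prove the theorems in order.

\subsection{Notation and set-up}

We write $h_T(x)=\max_{v\in T}v\cdot x$. Brackets $\langle\cdot\rangle$ denote Gibbs averages, and a prime marks a second independent sample from the Gibbs measure. A numerical subscript, as in $g_K$, denotes a constant function $\zeta$.

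\paragraph{Widths:}
The minimizer $\ell$ in~\eqref{EqG} is characterized by
\begin{equation}\label{EqEll}
a\int_0^1\frac{dt}{\ell(t)^2}=R^2,\qquad\text{where }\ \ell(t)=\ell+\int_0^t\zeta .
\end{equation}
The function $g_\zeta$ is nonincreasing in $\zeta$. By~\eqref{EqEll}, it satisfies $0\le\partial_Rg_\zeta\le\sqrt a$ and $0\le\partial_ag_\zeta\le R/(2\sqrt a)$.

The width $w_\zeta(T)$ is also nonincreasing in $\zeta$. It is unchanged by translations, reflections, and the addition of constant coordinates. It is additive over Cartesian products: each block of $B$ is a Brownian motion for the full filtration, and conversely we may use independent constructions for the blocks. Rescaling $\zeta$ gives $D(a,cT)=cD(a,T)$. Since $g_\zeta(ma,\sqrt mR)=mg_\zeta(a,R)$, we also have $D(ma,T^m)=mD(a,T)$.

\begin{lemma}\label{LemWidth}
Let $V,V'\in\R^d$ be defined on the same filtered space, with $\E\|V\|^2,\E\|V'\|^2\le R^2$.
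\begin{enumerate}
\item[(a)] $J_\zeta(V)\le g_\zeta(d,R)$.
\item[(b)] $|J_\zeta(V)-J_{\zeta'}(V')|\le(\sqrt d+R\|\zeta\|_\infty)\|V-V'\|_{L^2}+R^2\|\zeta-\zeta'\|_1$.
\item[(c)] If $T$ lies in the centered ball of radius $R$, then $w_{\zeta\wedge K}(T)\le w_\zeta(T)+g_K(d,R)$. Moreover, $g_K(d,R)\to0$ as $K\to\infty$.
\item[(d)] If $0<r<r'$ and $\Res(\pi,r)>0$, then $\Res(\pi,r')>\Res(\pi,r)$.
\end{enumerate}
\end{lemma}
\noindent The proof is in Appendix~\ref{AppWidth}. By (a) and (c), we always have $D(a,T)\ge0$.

\paragraph{Cascades:}
Let $F:[0,1)\to[0,1)$ be a right-continuous nondecreasing step function. The associated Ruelle cascade consists of random probability weights $(\omega_e)$ on the leaves of a tree, and an overlap $Q(e,e')\in[0,1]$ with $Q(e,e)=1$, such that
\[
\E\sum_{e,e'}\omega_e\omega_{e'}\mathbf 1\{Q(e,e')\le t\}=F(t),\qquad t<1 .
\]
Let $h_e\in\R^d$ be centered Gaussian vectors, independent of the weights, with $\E h_eh_{e'}^T=Q(e,e')I$. We use two standard facts~\cite[Theorems 2.9 and 4.4]{Pan}, valid for $\gamma>0$ and for the functions $\varphi$ considered below.
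\begin{itemize}
\item[(C1)] We have $\gamma^{-1}\E\log\sum_e\omega_e\exp(\gamma\varphi(h_e))=\Par_{\gamma F}(\varphi)$. Here $\Par_\zeta(\varphi)=\Phi(0,0)$, where $\Phi$ solves the Parisi equation
\[
\partial_t\Phi+\tfrac12\big(\Delta\Phi+\zeta(t)\|\nabla\Phi\|^2\big)=0,\qquad\Phi(1,\cdot)=\varphi .
\]
\item[(C2)] Multiplying $\omega_e$ by $\exp(\gamma\varphi(h_e))$ and normalizing does not change the averaged law of $Q$.
\end{itemize}

\begin{lemma}\label{LemPar}
Let $\zeta$ be a step function. If $T$ lies on the centered sphere of radius $R$, and $\varphi_0(y)=-y^2/2$ for $y\in\R$, then
\[
\Par_\zeta(h_T)=w_\zeta(T)+\frac{R^2}2\int_0^1\zeta,
\qquad
\Par_\zeta(\varphi_0)=-\frac12\int_0^1\frac{dq}{1+\int_q^1\zeta}.
\]
\end{lemma}
\noindent The proof is in Appendix~\ref{AppPar}. Both formulas are continuous in $\zeta\in L^1$, and we use them to define $\Par_\zeta$ for general $\zeta$.

\paragraph{Perturbation:}
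Let $x_1,x_2,\dots$ be independent and uniform on $[1,2]$. Let $\Xi_j$ be independent centered Gaussian processes, indexed by unit vectors, with covariance $(u\cdot u')^j$. Put
\[
\Xi(u)=\sum_{j\ge1}2^{-j}x_j\Xi_j(u).
\]
Given $x$, the covariance of $\Xi$ is a $2$-Lipschitz function of $u\cdot u'$ and is bounded by $2$. By Jensen's inequality, adding $L\Xi$ to a Hamiltonian therefore raises its expected log-partition function by an amount in $[0,L^2]$.

Suppose that $v$ ranges over a finite set, and that the numbers $E(v),\Delta(v)$ and unit vectors $u_1(v),u_2(v)$ are deterministic. Jensen's inequality, followed by Gaussian integration by parts, gives
\begin{equation}\label{EqSwap}
\E\log\sum_ve^{E-\Delta+L\Xi(u_2)}\ge\E\log\sum_ve^{E+L\Xi(u_1)}-\E\big\langle\Delta+4L^2\|u_1-u_2\|\big\rangle,
\end{equation}
where the Gibbs weights are $e^{E+L\Xi(u_1)}$.

The next lemma says that a large constant $L$ makes any measure behave like a cascade.

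\begin{lemma}\label{LemReg}
Fix $\gamma>0$, and let $\varphi$ be one of the functions in Lemma~\ref{LemPar}. There is a function $\eps(L)$, tending to zero as $L\to\infty$, with the following property. Let $\nu$ be any finitely supported probability measure on unit vectors, in any dimension. Let $\langle\cdot\rangle$ be the Gibbs average for $e^{L\Xi(u)}\nu(du)$, and let $F_x(t)=\E[\langle\mathbf 1\{u\cdot u'\le t\}\rangle\mid x]$. If $h(u)$ is an independent centered Gaussian field with covariance $(u\cdot u')I$, then
\[
\E\,\Big|\,\gamma^{-1}\E\big[\log\langle e^{\gamma\varphi(h(u))}\rangle\,\big|\,x\big]-\Par_{\gamma F_x}(\varphi)\Big|\le\eps(L).
\]
\end{lemma}
\noindent Appendix~\ref{AppReg} derives this from Panchenko's theorem. Since it is uniform in $\nu$, we can apply it conditionally on the measurement matrix.

\subsection{Proof of Theorem~\ref{ThmAch}}\label{SecAch}

\paragraph{Reduction:}
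We will show that if $k$ is a positive integer and $T$ is a finite subset of the sphere of radius $\sqrt k$ in $\R^d$, then
\begin{equation}\label{EqClaim}
\limsup_{m\to\infty}\frac{\mu_m}m\le D(k,T)+5\sqrt k,
\qquad \mu_m:=\E\min_{v\in T^m}\|Gv\|,\quad G\in\R^{km\times dm}.
\end{equation}
This implies the theorem. First let $T$ be finite, with radius $R$. Apply~\eqref{EqClaim} to $cT^M$, where $k=\lceil aM\rceil+1$ and $c=\sqrt{k/(MR^2)}$. Deleting rows lowers the minimum, and a bounded number of leftover blocks changes its mean by $O(\sqrt m)$. The limit superior in the theorem is therefore at most $D(k/M,T)+O(M^{-1/2})$, and we let $M\to\infty$.

For compact $T$, take a finite $\delta$-net $T_\delta\subset T$. By Lemma~\ref{LemWidth}(b,c),
\[
D(a,T_\delta)\le D(a,T)+(\sqrt d+RK)\delta+g_K(d,R).
\]
Let $\delta\to0$ and then $K\to\infty$.

\paragraph{A perturbed free energy:}
Let $S$ be the full sphere of radius $\sqrt k$ in $\R^k$. Put $\gamma=1+\log|T|$. Fix $L$ such that Lemma~\ref{LemReg} holds with $\eps(L)\le\frac12$ for both $h_T$ and $h_S$. Implicit constants below may depend on $k$, $T$ and $L$. With $G$ as in~\eqref{EqClaim}, define
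\[
f_m=-\frac1\gamma\,\E\log\sum_{v\in T^m}\exp\Big(-\gamma\|Gv\|+L\,\Xi\Big(\frac{Gv}{\|Gv\|}\Big)\Big).
\]
Then $f_m\le\mu_m\le f_m+m+L^2$. We will prove that
\begin{equation}\label{EqIncr}
f_m\ge2\sqrt k\,m\quad\Longrightarrow\quad f_{m+1}-f_m\le D(k,T)+2\sqrt k+o(1).
\end{equation}
Appending a fixed block to a minimizer shows that $\mu_{m+1}\le\mu_m+O(\sqrt m)$. So when the hypothesis of~\eqref{EqIncr} fails, we have $f_{m+1}\le3\sqrt k\,m+O(\sqrt m)$. With $c_0=D(k,T)+4\sqrt k$, both cases give, for large $m$,
\[
f_{m+1}-c_0(m+1)\le\max\{f_m-c_0m,\,0\}.
\]
Hence $\limsup f_m/m\le c_0$, and~\eqref{EqClaim} follows.

It remains to prove~\eqref{EqIncr}. Put $n=km$, and from now on let $G$ be $(n+k)\times dm$. Write $N(v)=\|Gv\|$ and $u(v)=Gv/N(v)$. For $U\in\{T,S\}$, let $H$ be an independent standard Gaussian matrix with $n+k$ rows and with $d$ or $k$ columns, respectively. Define
\[
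A(U)=-\frac1\gamma\,\E\log\sum_{v\in T^m}\exp\Big(-\gamma\min_{z\in U}\|Gv+Hz\|+L\,\Xi(u(v))\Big).
\]
We compare $f_{m+1}$ with $A(T)$, then $A(S)$ with $f_m$, and finally $A(T)$ with $A(S)$.

Since $\mu_m\ge2\sqrt k\,m$, Gaussian concentration shows that a standard Gaussian matrix $G'$ with at least $n$ rows satisfies $\min_{T^m}\|G'v\|\ge\sqrt k\,m$, except with probability $e^{-m/2}$. Also $\|H^TH-nI\|\le m^{2/3}$, except with probability $O(e^{-cm^{1/3}})$. All log-partition functions below have polynomially bounded second moments. We may therefore work on these good events, at a cost of $o(1)$.

\paragraph{Adding a block:}
Take $U=T$. The matrix $[G,H]$ is the one that defines $f_{m+1}$. In that partition function, keep for each $v$ only the term with the minimizing $z\in T$. The direction of $Gv+Hz$ is within $O(m^{-1/2})$ of $u(v)$, uniformly in $v$. Hence~\eqref{EqSwap} gives
\begin{equation}\label{EqStep1}
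f_{m+1}\le A(T)+o(1).
\end{equation}

\paragraph{Adding a sphere:}
Take $U=S$. The point is that $k$ spherical coordinates almost cancel $k$ rows. Let $P_H$ be the projection onto the range of $H$. Set
\[
\widetilde G=(I-P_H)G,\qquad y(v)=P_HGv,\qquad\widetilde u(v)=\widetilde Gv/\|\widetilde Gv\|.
\]
Condition on $H$. In an orthonormal basis of the complement of its range, $\widetilde G$ is a standard $n\times dm$ Gaussian matrix. Thus the weights $\exp(-\gamma\|\widetilde Gv\|+L\Xi(\widetilde u(v)))$ define $f_m$. Each $y(v)$ is independent of these weights, and has law $N(0,nI_k)$ because $\|v\|^2=n$.

Choose $z\in S$ with $Hz$ antiparallel to $y(v)$. Then $\|Gv+Hz\|^2=\|\widetilde Gv\|^2+(\|y(v)\|-\|Hz\|)^2$. On the good event, which depends only on $(H,\widetilde G)$, it follows that
\[
\|Gv+Hz\|\le\|\widetilde Gv\|+\frac{(\|y(v)\|-\|Hz\|)^2}{2\sqrt k\,m},
\qquad
\|u(v)-\widetilde u(v)\|\le\frac{2\|y(v)\|}{\sqrt k\,m}.
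\]
Here $\|Hz\|=\sqrt{nk}+O(m^{1/6})$ and $\E(\|y(v)\|-\sqrt{nk})^2\le2n$. Apply~\eqref{EqSwap} conditionally on $(G,H)$, with $u_1=\widetilde u$ and $u_2=u$, and then average over $y$. We obtain
\begin{equation}\label{EqStep2}
A(S)\le f_m+\sqrt k+o(1).
\end{equation}

\paragraph{Comparing the two cavities:}
Let $h(u)=-H^Tu$. Given $G$, this is a Gaussian field with covariance $(u\cdot u')I$. Abbreviating $N=N(v)$ and $h=h(u(v))$, we have
\[
\|Gv+Hz\|^2=(N-h\cdot z)^2+\|Hz\|^2-(h\cdot z)^2 .
\]
On the good event, $\|Hz\|^2=nk+O(m^{2/3})$ and $|h\cdot z|\le\|Hz\|=O(\sqrt m)$. Hence, uniformly in $v\in T^m$ and $z\in U$,
\begin{equation}\label{EqExpand}
\|Gv+Hz\|=N+\frac{nk}{2\max\{N,\sqrt k\,m\}}-h\cdot z+O\big(m^{-1/3}(1+\|h\|)\big).
\end{equation}
Denote the sum of the first two terms by $N_1(v)$. It depends neither on $U$ nor on $H$. Let $\langle\cdot\rangle$ be the Gibbs average with weights $\exp(-\gamma N_1(v)+L\Xi(u(v)))$.

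The function $\theta\mapsto\E\log\langle\exp(\gamma h_U(h)+\theta(1+\|h\|))\rangle$ is convex. By Jensen's inequality it is bounded on $[-1,1]$, uniformly in $m$. It is therefore uniformly Lipschitz near zero, so the error in~\eqref{EqExpand} contributes $o(1)$ to $A(U)$. Thus
\[
A(U)=A_0-\frac1\gamma\,\E\log\big\langle e^{\gamma h_U(h)}\big\rangle+o(1),
\]
where $A_0$ does not depend on $U$.

Now apply Lemma~\ref{LemReg} conditionally on $G$. The resulting random function $\zeta=\gamma F_x$ is the same for $U=T$ and $U=S$. These sets have the same radius, so Lemmas~\ref{LemPar} and~\ref{LemWidth}(a) give
\begin{equation}\label{EqStep3}
A(T)-A(S)\le\E[w_\zeta(S)-w_\zeta(T)]+1+o(1)\le D(k,T)+1+o(1).
\end{equation}
Adding~\eqref{EqStep1}, \eqref{EqStep2} and~\eqref{EqStep3} proves~\eqref{EqIncr}.\qed

\subsection{Proof of Theorem~\ref{ThmConv}}\label{SecConv}

\paragraph{Reduction:}
By homogeneity, take $R=\sqrt n$. Replacing $T$ by a $\delta\sqrt n$-net of $T$ lowers its width, and raises the expected minimum by $O(\delta n)$. By Lemma~\ref{LemWidth}(b,c), replacing $\zeta$ by a step function just below $\zeta\wedge K$ lowers $g_\zeta-w_\zeta$ by at most $\delta n$, if $K=K(C,\delta)$ is large.

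It therefore suffices to prove the following. Fix $\delta,K,C'>0$. Let $\log|T|\le C'n$, let $\zeta\le K$ be a step function, and suppose that
\[
\tau:=g_\zeta(1,1)-w_\zeta(T)/n\ge\delta .
\]
Then $\E\min_T\|Gv\|\ge(\tau-3\delta)n$ for all $n\ge n_0(\delta,K,C')$.

\paragraph{Interpolation:}
Fix $\gamma>\max\{K/\delta,\,2C'/\delta^2\}$. Fix $L$ such that Lemma~\ref{LemReg} holds for $\varphi_0$ with $\eps(L)\le\delta^2$. Take a cascade with distribution function $\widehat F=\zeta/(\gamma\tau)<1$. Let $G_1,G_2,\dots$ be independent standard Gaussian vectors in $\R^d$, and let $N_\theta$ be an independent Poisson variable with mean $n\theta$. For $\theta\in[0,1]$, define
\[
\Lambda(\theta)=\frac1{\gamma n}\,\E\log\sum_{v\in T}\sum_e\omega_e\exp\Big(-\frac\gamma{2n}\sum_{i\le N_\theta}(G_i\cdot v)^2+\gamma\tau\sqrt{1-\theta}\;h_e\cdot v+L\,\Xi\Big(\frac v{\sqrt n}\Big)\Big).
\]
By (C1) and Lemma~\ref{LemPar}, for large $n$,
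\begin{equation}\label{EqEnds}
\Lambda(0)\le\tau\Big(\frac{w_\zeta(T)}n+\frac12\int_0^1\zeta\Big)+\delta^2,
\qquad
\Lambda(1)\ge-\frac{\E\min_T\|Gv\|^2}{2n^2}-\delta^2 .
\end{equation}
For the second bound, keep only the minimizer for the first $n$ rows, and use $\E(N_1-n)_+\le\sqrt n$.

Let $O=v\cdot v'/n$ and $Q=Q(e,e')$ be the overlaps of two Gibbs samples. Differentiating the Poisson law and integrating by parts gives
\begin{equation}\label{EqDeriv}
\Lambda'(\theta)=\frac1\gamma\,\E\log\big\langle e^{-\gamma(G_0\cdot v)^2/(2n)}\big\rangle-\frac{\gamma\tau^2}2\big(1-\E\langle OQ\rangle\big),
\end{equation}
where $G_0$ is a fresh row. Put
\[
F(q)=\E\langle\mathbf 1\{O\le q\}\rangle,\qquad\lambda(q)=1+\gamma\int_q^1F .
\]
Apply Lemma~\ref{LemReg} conditionally on the rows, the cascade and the fields $h_e$. The formula for $\Par_\zeta(\varphi_0)$ is concave in $\zeta$, so by Jensen's inequality the first term of~\eqref{EqDeriv} is at most $-\frac12\int_0^1dq/\lambda(q)+\delta^2$.

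By (C2), applied conditionally on the rows and on $\Xi$, the overlap $Q$ has distribution function $\widehat F$. Hence
\[
1-\E\langle OQ\rangle\ge\int_0^1\!\!\int_0^1\E\langle\mathbf 1\{O\le q\text{ or }Q\le t\}\rangle\,dq\,dt
\ge\int_0^1\!\!\int_0^1\max\{F(q),\widehat F(t)\}\,dq\,dt .
\]

\paragraph{Eliminating the unknown overlap law:}
Let $\ell(t)$ be given by~\eqref{EqEll} with $a=R=1$. The function $q(t)=\int_0^t\ell^{-2}$ increases from $0$ to $1$. We bound the maximum below by $F(q)$ where $q>q(t)$, and by $\widehat F(t)$ elsewhere. After substituting $q=q(t)$ in $\int dq/\lambda$, we get
\[
-\Lambda'(\theta)+\delta^2\ge\frac12\int_0^1\Big(\frac1{\ell(t)^2\lambda(q(t))}+\tau^2\lambda(q(t))\Big)dt-\frac{\tau^2}2+\frac\tau2\int_0^1\zeta(t)q(t)\,dt .
\]
The first integrand is at least $2\tau/\ell(t)$. Integration by parts gives $\int\zeta q=\ell(1)-\int\ell^{-1}$. Therefore
\[
-\Lambda'(\theta)+\delta^2\ge\frac\tau2\Big(\ell(1)+\int_0^1\frac{dt}{\ell(t)}\Big)-\frac{\tau^2}2
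=\tau\Big(g_\zeta(1,1)+\frac12\int_0^1\zeta\Big)-\frac{\tau^2}2 .
\]
Integrating over $\theta$ and using~\eqref{EqEnds} yields $\E\min_T\|Gv\|^2\ge(\tau^2-6\delta^2)n^2$. The minimum is a $\sqrt n$-Lipschitz function of $G$, so its variance is at most $n$. Its mean is thus at least $(\tau-3\delta)n$ for large $n$.\qed

\subsection{Proof of Theorem~\ref{ThmLand}}\label{SecLand}

Treating the noise as an extra column, we can write
\begin{equation}\label{EqEmbed}
\frac{\|Y-Xb\|}{\sqrt p}=\frac{\|Gv\|}p,\qquad v=(\beta^*-b,\ \sigma\sqrt p),\qquad\|v\|=r(\emp(b))\sqrt p .
\end{equation}
Almost surely $\|G\|=O(\sqrt p)$. For a deterministic set of vectors of norm $O(\sqrt p)$, the minimum of $\|Gv\|/p$ is exponentially concentrated about its mean. So bounds in expectation give almost sure bounds.

\paragraph{Lower bound:}
We first prove (b), and may assume $r>0$. Fix $\zeta$. Let $T$ be the set of $b\in\R^p$ such that $\emp(b)$ is within $\delta$ of $\pi$ in the bounded Lipschitz metric, and $|r(\emp(b))-r|\le\delta$. Project the corresponding vectors $v$ onto the sphere of radius $r\sqrt p$. Theorem~\ref{ThmConv} and Lemma~\ref{LemWidth}(b) give
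\[
\E\min_{b\in T}\frac{\|Y-Xb\|}{\sqrt p}\ge g_\zeta(\alpha,r)-\frac{w_\zeta(T)}p-O(\delta)-o(1),
\]
where the implicit constant may depend on $\zeta$ and $r$.

Given a random $V\in T$, choose an independent uniform coordinate $i$ and reveal it at time zero. The $i$th coordinates of $\beta^*$, $V$ and $B$ form a scalar construction with value $J_\zeta(V)/p$. Its law $\E\,\emp(V)$ is within $\delta$ of $\pi$ and has bounded second moments. We now use the following lemma, proved in Appendix~\ref{AppUSC}.

\begin{lemma}\label{LemUSC}
If $\pi_j\to\pi$ weakly with bounded second moments, then $\limsup_jw_\zeta(\pi_j)\le w_\zeta(\pi)$.
\end{lemma}

\noindent It shows that $\limsup_{\delta\to0}\limsup_pw_\zeta(T)/p\le w_\zeta(\pi)$. Letting $\delta\to0$ and optimizing over $\zeta$ proves (b) for the given $(\pi,r)$. The concentration step is needed only for a countable base of neighborhoods of such pairs. Hence one null set serves for all $(\pi,r)$.

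\paragraph{Upper bound:}
For (a), fix $K,\delta>0$. Let $\bar\beta$ and $\bar b$ be finitely valued functions of $\beta$ and $b$, within $\delta$ of them in $L^2(\pi)$, and let $\bar\pi$ be their joint law. For large $M$, choose $\beta^0,b^0\in\R^M$ whose coordinate pairs lie in the support of $\bar\pi$ and whose joint empirical law tends to $\bar\pi$. Let $T_0$ consist of the vectors $(\beta^0-b,\sigma\sqrt M)$ for which $(\beta^0,b)$ has the same empirical law as $(\beta^0,b^0)$. This set lies on a sphere of radius $(r(\pi)+O(\delta)+o(1))\sqrt M$.

Fix $\zeta\le K$ and a nearly optimal construction for $w_\zeta(\pi)$. Take $M$ independent copies, with the $i$th conditioned on the time-zero event $\{\bar\beta=\beta_i^0\}$. By the law of large numbers, the resulting vector of values $\bar b$ becomes admissible for $T_0$ after changing $o(M)$ coordinates in expectation. Lemma~\ref{LemWidth}(b) then gives
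\[
\liminf_{M\to\infty}\,w_\zeta(T_0)/M\ge w_\zeta(\pi)-C(1+K)\delta ,
\]
where $C$ depends only on $\pi$, $\sigma$ and $\alpha$. This is uniform over $\zeta\le K$, because these functions form a compact subset of $L^1$. By Lemma~\ref{LemWidth}(c),
\[
\limsup_{M\to\infty}\,D(\alpha M,T_0)/M\le\Res(\pi)+C(1+K)\delta+g_K(1,C).
\]
Given $\eta>0$, choose $K$ large, then $\delta\le\eta$ small, then $M$ large, so that $D(\alpha M,T_0)/M\le\Res(\pi)+\eta$.

After a permutation, $\beta^*$ is within $O(\delta\sqrt p)$ of the vector formed by $m=\lfloor p/M\rfloor$ copies of $\beta^0$ and padded with zeros. Apply Theorem~\ref{ThmAch} to $T_0^m$, whose $m$ constant coordinates together play the role of the noise coordinate in~\eqref{EqEmbed}. Almost surely, for large $p$, we obtain $b$ with
\[
\mathsf W_2(\emp(b),\pi)=O(\eta),\qquad\|Y-Xb\|/\sqrt p\le\Res(\pi)+O(\eta).
\]
Some rearrangement of $c$ lies within $O(\eta\sqrt p)$ of $b$, and so satisfies the same bounds. Letting $\eta\to0$ slowly and using (b) proves (a).\qed

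\subsection{Proofs of Theorem~\ref{ThmBSS} and Corollary~\ref{CorOther}}\label{SecBSS}

We need two small-ball estimates, proved in Appendix~\ref{AppSmall}.

\begin{lemma}\label{LemSmall}
In the setting of Theorem~\ref{ThmBSS}, there is $c>0$ such that almost surely, for large $p$:
\begin{enumerate}
\item[(a)] every $s$-sparse $b$ satisfies $\|Y-Xb\|\ge c\,r(\emp(b))\sqrt p$;
\item[(b)] the least squares residual $z$ for any set of at most $s$ columns satisfies $\|X^Tz\|\ge c\|z\|$.
\end{enumerate}
\end{lemma}

\paragraph{The limit:}
Define $\Res_*$ for now as an infimum. Every $\pi\in\Pi_\kappa$ can be realized in Theorem~\ref{ThmLand}(a) by $s$-sparse vectors. Hence $\limsup\|Y-X\widehat\beta\|/\sqrt p\le\Res_*$, and $\Res_*\ge c\sigma$ by Lemma~\ref{LemSmall}(a). The same lemma shows that $r(\emp(\widehat\beta))$ is bounded.

Consider a subsequence along which $\emp(\widehat\beta)\to\pi$ weakly and $r(\emp(\widehat\beta))\to r$. Then $\pi\in\Pi_\kappa$ and $r\ge r(\pi)$. By Theorem~\ref{ThmLand}(b),
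\[
\Res_*\le\Res(\pi)\le\Res(\pi,r)\le\liminf\|Y-X\widehat\beta\|/\sqrt p\le\Res_* .
\]
So the residual converges and $\pi$ is a minimizer. Lemma~\ref{LemWidth}(d) forces $r=r(\pi)$, which upgrades weak convergence to convergence in $\mathsf W_2$.

Suppose that a minimizer had $\pi(b\ne0)=\kappa'<\kappa$. By Theorem~\ref{ThmLand}(a), some set of $(\kappa'+o(1))p$ columns would have a least squares residual $z$ with $\|z\|/\sqrt p\to\Res_*$. Take a gradient step of size $\|X\|^{-2}$ on the $\lceil(\kappa-\kappa')p/2\rceil$ coordinates where $|X^Tz|$ is largest. The result is $s$-sparse. By Lemma~\ref{LemSmall}(b), the step reduces $\|z\|^2$ by a fixed fraction, which is a contradiction. This proves Theorem~\ref{ThmBSS}(a).

\paragraph{Failure of replica symmetry:}
Clearly $\Res_{\rm RS}\le\Res_*$. Suppose that equality holds. Let $\pi$ minimize $\Res$ over $\Pi_\kappa$, and write $r=r(\pi)$. Then
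\[
\Res(\pi)=\sqrt\alpha\,r-w_0(\pi)=\Res_{\rm RS}.
\]
Set $\ell=\sqrt\alpha/r$ and $U=\beta+B_1/\ell$. Let $b^\circ=U\mathbf 1\{|U|>\theta\}$, where $\theta>0$ satisfies $\mathbb P(|U|>\theta)=\kappa$. If $(\beta,b')$ has law $\pi'\in\Pi_\kappa$, then
\begin{equation}\label{EqRS}
\Res_{\rm RS}\le\frac{\ell\,r(\pi')^2}2+\frac\alpha{2\ell}-\E[b'B_1]=\frac\ell2\,\E(b'-U)^2+\text{const}.
\end{equation}

Fix a small $\eta>0$ and let $\zeta=\mathbf 1_{[1-\eta,1)}$. For $z>0$, take a construction $(\beta,b^z)\sim\pi$ whose value is within $z^2$ of $w_{z\zeta}(\pi)$. As $z\to0$ we have $\E[b^zB_1]\to w_0(\pi)$, so~\eqref{EqRS} is asymptotically an equality for $b'=b^z$. Comparing with $b'=b^\circ$, and using $\mathbb P(b^z\ne0)\le\kappa$, gives
\[
\limsup_{z\to0}\E\big[(b^z-U)^2+\theta^2\mathbf 1\{b^z\neq0\}-\min\{U^2,\theta^2\}\big]\le0 .
\]
The integrand is nonnegative. When $|U|\ne\theta$, it is small only if $b^z$ is close to $b^\circ$. Thus $b^z-b^\circ\to0$ in probability, and also in $L^2$ because both variables have fixed laws. Consequently
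\[
w_{z\zeta}(\pi)\le w_0(\pi)-\frac z2\int_{1-\eta}^1\E\operatorname{Var}(b^\circ\mid\beta,B_t)\,dt+o(z).
\]
For $t$ near one, $\beta+B_t/\ell$ is within $\sqrt{1-t}$ of the jump at $\theta$ with probability of order $\sqrt{1-t}$. On that event the conditional variance is bounded below. So the integral is at least $c\eta^{3/2}$.

On the other hand, Lemma~\ref{LemWidth}(a) with $d=1$ and $V=rB_1/\sqrt\alpha$ gives $g_{z\zeta}(\alpha,r)\ge\sqrt\alpha\,r-zr^2\eta^2/4$. Therefore
\[
\Res(\pi)\ge\Res_{\rm RS}+\frac z2\Big(c\eta^{3/2}-\frac{r^2\eta^2}2\Big)+o(z).
\]
Taking $\eta$ small and then $z$ small gives a contradiction. This proves Theorem~\ref{ThmBSS}(b).\qed

\paragraph{Proof of the corollary:}
In (a), either hypothesis forces $\|b\|^2=O(p)$ for minimizers. The lower bound and the claim about limit points follow from Theorem~\ref{ThmLand}(b) and the lower semicontinuity of $\rho$. For the upper bound, apply Theorem~\ref{ThmLand}(a) to a typical i.i.d.\ sample $c$ from the second marginal of $\pi$.

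In (b), the lower bound is Theorem~\ref{ThmLand}(b) with $\beta^*=0$, $\sigma=0$ and $r=1$. For the upper bound, apply Theorem~\ref{ThmLand}(a) with $\sigma^2=1-\E_\pi b^2$. One column of $X$, with coefficient $\sigma\sqrt p$, plays the role of the noise.\qed

\section{Conclusion}\label{SecConc}

We have shown that Gordon's inequality becomes an asymptotic equality for nonconvex product sets once the Gaussian width is replaced by martingale widths. This gives the least squares landscape under Gaussian measurements, and with it an exact description of best subset selection under linear sparsity.

Several questions remain. First, we have not determined the optimal function $\zeta$, beyond showing that $\zeta=0$ is not optimal for best subset selection. Nor have we characterized when the minimizing law is unique. Second, the comparison with a sphere relies on the Euclidean loss, and other losses would need a substitute for it. Third, Theorem~\ref{ThmLand} describes global optima. It would be interesting to know which parts of the landscape can be reached in polynomial time.

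\appendix

\section{Proof of Lemma~\ref{LemWidth}}\label{AppWidth}

(a) Take a partition $0=t_0<\dots<t_N=1$, and let $\Delta_j=V_{t_{j+1}}-V_{t_j}$. By orthogonality of martingale increments,
\[
\E[V\cdot B_1]\le\sum_j\Big(\frac{\ell(t_j)}2\,\E\|\Delta_j\|^2+\frac{d\,(t_{j+1}-t_j)}{2\ell(t_j)}\Big),
\qquad
\int_0^1\zeta\,\E\|V-V_t\|^2\ge\sum_j(\ell(t_j)-\ell)\,\E\|\Delta_j\|^2 .
\]
Combine these, use $\sum_j\E\|\Delta_j\|^2\le R^2$, and refine the partition.

(b) This follows from Cauchy--Schwarz, because $V\mapsto V-V_t$ is a contraction in $L^2$.

(c) We may assume that $t_0=\inf\{t:\zeta(t)>K\}<1$. Given $V$, draw $V'$ from the conditional law of $V$ given $\mathcal F_{t_0}$, using fresh randomness, and reveal it at time $t_0$. Then $V'$ has the same conditional variances as $V$ before $t_0$, and zero conditional variance afterwards. Hence
\[
J_{\zeta\wedge K}(V)-J_\zeta(V')=\E[V\cdot(B_1-B_{t_0})]-\frac K2\int_{t_0}^1\E\|V-V_t\|^2\,dt .
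\]
The argument of (a), applied on $[t_0,1]$, bounds this by $g_K(d,R)$. Taking $\ell=1/K$ gives $g_K(d,R)\le(R^2+d\log(1+K^2))/(2K)$.

(d) Consider any $\zeta$ with $g_\zeta(\alpha,r)\ge\Res(\pi,r)/2$. Since $w_\zeta(\pi)\ge0$, this includes all nearly optimal $\zeta$. Let $\ell$ be the minimizer for $g_\zeta(\alpha,r')$. Then
\[
g_\zeta(\alpha,r')\ge g_\zeta(\alpha,r)+\ell\,(r'^2-r^2)/2,
\]
so it suffices to bound $\ell$ away from zero. Suppose that $\ell$ is small. By~\eqref{EqEll}, $\ell(t)$ reaches $2\ell$ at a time $t_1\le4r'^2\ell^2/\alpha$. By convexity, $\ell(t)\ge\ell t/t_1$ for $t\ge t_1$. Hence $\int_0^1dt/\ell(t)\le(t_1/\ell)(1+\log(1/t_1))$. This tends to zero with $\ell$, and then so does $g_\zeta(\alpha,r')$. That contradicts the choice of $\zeta$.\qed

\section{Proof of Lemma~\ref{LemPar}}\label{AppPar}

For $\varphi=h_T$, the solution $\Phi$ is given by the Cole--Hopf transform on each interval where $\zeta$ is constant. It is Lipschitz in $x$, and smooth in $x$ for $t<1$. Let $\xi$ be a bounded progressively measurable process, and let $dZ=\zeta\xi\,dt+dB$ with $Z_0=0$. By It\^o's formula, $\Phi(t,Z_t)-\frac12\int_0^t\zeta\|\xi\|^2$ has drift $-\frac12\zeta\|\xi-\nabla\Phi\|^2$. As in~\cite{AC}, it follows that on any filtered space,
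\begin{align*}
\Phi(0,0)&=\sup_\xi\E\Big[h_T(Z_1)-\frac12\int_0^1\zeta\|\xi_t\|^2dt\Big]\\
&=\sup_{\xi,\;V\in T}\E\Big[V\cdot B_1+\int_0^1\zeta\Big(V_t\cdot\xi_t-\frac12\|\xi_t\|^2\Big)dt\Big].
\end{align*}
The best choice is $\xi_t=V_t$. Since $\E\|V_t\|^2=R^2-\E\|V-V_t\|^2$, the first formula follows.

For $\varphi_0$, put $\lambda(t)=1+\int_t^1\zeta$. Direct substitution shows that $\Phi(t,y)=-y^2/(2\lambda(t))-\frac12\int_t^1\lambda^{-1}$.\qed

\section{Proof of Lemma~\ref{LemReg}}\label{AppReg}

We use the following result of Panchenko and Talagrand; see~\cite{PanU} and~\cite[Theorems 2.13--2.17]{Pan}. Let $(O_{il})_{i,l\ge1}$ be a positive semidefinite random array with unit diagonal, whose law is invariant under finite permutations of the indices. Suppose that for all $k\ge2$, $j\ge1$ and bounded continuous functions $f$ of $(O_{il})_{i,l\le k}$,
\begin{equation}\label{EqGG}
k\,\E[fO_{1,k+1}^j]-\E[f]\,\E[O_{12}^j]-\sum_{l=2}^k\E[fO_{1l}^j]=0 .
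\end{equation}
Then $O_{12}\ge0$ almost surely. Moreover, the array is the limit in law of the overlap arrays of any cascades whose overlap laws converge to the law of $O_{12}$.

\paragraph{Approximate identities:}
We recall the standard argument~\cite[Section 3.2]{Pan}, to check that it is uniform in $\nu$. In this paragraph, $\E$ is conditional on $x$, and constants depend only on $j$ and $f$. Put $y=L2^{-j}x_j$, and let $\psi(y)=\log\int e^{L\Xi}d\nu$.

Integration by parts gives $\E\psi'(y)=y(1-\E\langle(u\cdot u')^j\rangle)=O(L)$. Hence the average over $x_j$ of $\E\psi''=\E\langle(\Xi_j-\langle\Xi_j\rangle)^2\rangle$ is $O(1)$. Gaussian concentration gives $\E|\psi-\E\psi|=O(L)$. By convexity,
\[
\E|\psi'(y)-\E\psi'(y)|\le\E\psi'(y+\sqrt L)-\E\psi'(y-\sqrt L)+O(\sqrt L),
\]
and the average of the right side over $x_j$ is $O(\sqrt L)$. Thus $\E\langle|\Xi_j-\E\langle\Xi_j\rangle|\rangle$ has average $O(\sqrt L)$.

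Let $u^1,u^2,\dots$ be Gibbs samples, and put $O_{il}=u^i\cdot u^l$. By integration by parts, $\E\langle f\rangle\E\langle\Xi_j\rangle-\E\langle f\,\Xi_j(u^1)\rangle$ equals $y$ times the left side of~\eqref{EqGG}. The absolute value of that left side therefore has average $O(L^{-1/2})$ over $x$, uniformly in $\nu$.

\paragraph{Continuity of the functional:}
Truncate $\varphi$ at $\pm K$. For any random measure independent of $h$, Jensen's inequality bounds $\log\langle e^{\gamma\varphi(h)}\rangle$ in $L^2$, with or without truncation. The truncation changes $\langle e^{\gamma\varphi(h)}\rangle$ by $o(1)$ in $L^1$ as $K\to\infty$. Both statements are uniform in the measure, so the expected logarithm also changes by $o(1)$ uniformly.

After truncation, the logarithm can be approximated uniformly by a polynomial. Integrating out $h$ then leaves the expectation of a continuous function of finitely many overlaps. Hence $\E\log\langle e^{\gamma\varphi(h)}\rangle$ is a continuous functional of the law of the overlap array.

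\paragraph{Conclusion:}
Suppose that the lemma fails along measures $\nu_i$, with $L_i\to\infty$. The discrepancy in the lemma is uniformly bounded. We can therefore choose $x^{(i)}$ for which it stays away from zero, while the errors in~\eqref{EqGG} tend to zero for all $j$, $k$ and monomials $f$.

Along a subsequence, the overlap arrays converge in law to an array satisfying~\eqref{EqGG}. Let $F$ be the distribution function of its entry $O_{12}$. By the cited result, (C1) and the continuity just proved, $\gamma^{-1}\E\log\langle e^{\gamma\varphi(h)}\rangle\to\Par_{\gamma F}(\varphi)$. Also $F_{x^{(i)}}\to F$ in $L^1[0,1]$, so $\Par_{\gamma F_{x^{(i)}}}(\varphi)$ has the same limit. This is a contradiction.\qed

\section{Proof of Lemma~\ref{LemUSC}}\label{AppUSC}

Take nearly optimal constructions $(\beta^j,b^j,B^j)$, and a grid $t_i=i/N$. Along a subsequence that realizes the limit superior, $(\beta^j,B^j,b^j_{t_0},\dots,b^j_{t_N})$ converges in law to some $(\beta,B,c_0,\dots,c_N)$. Put $b=c_N$, so that $(\beta,b)\sim\pi$.

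Let $\mathcal F_t$ be generated by $\beta$, the path of $B$ up to time $t$, and the $c_i$ with $t_i\le t$. Independence is preserved under weak limits, so $B$ is a Brownian motion for this filtration. Uniform integrability gives $\E[b^jB_1^j]\to\E[bB_1]$. For $t\in[t_i,t_{i+1})$, Fatou's lemma gives
\[
\E(b-b_t)^2\le\E(b-c_i)^2\le\liminf_j\E(b^j-b^j_{t_i})^2 .
\]
The functions $t\mapsto\E(b^j-b_t^j)^2$ are monotone and uniformly bounded. So rounding $t$ down to the grid changes $J_\zeta(b^j)$ by $O(\|\zeta\|_\infty/N)$. Hence $w_\zeta(\pi)\ge\limsup_jw_\zeta(\pi_j)-O(\|\zeta\|_\infty/N)$, and we let $N\to\infty$.\qed

\section{Proof of Lemma~\ref{LemSmall}}\label{AppSmall}

(a) For $s$-sparse $b$, the vectors $v$ in~\eqref{EqEmbed} lie in at most $2^p$ subspaces of dimension $s+1$. The union of their unit spheres has an $\eps$-net of size at most $2^p(3/\eps)^{s+1}$. On the event $\|G\|\le C\sqrt p$, a unit vector with $\|Gv\|\le\eps\sqrt p$ yields a net point with $\|Gv\|\le(C+1)\eps\sqrt p$. For a given point, this has probability at most $(C'\eps)^n$. Since $\kappa<\alpha$, the union bound is summable in $p$ when $\eps$ is small.

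(b) Fix a set $I$ of at most $s$ columns. Condition on $X_I$, $W$ and $X_{I^c}\beta^*_{I^c}$, which determine the residual $z$. The projection of $X_{I^c}^Tz$ orthogonally to $\beta^*_{I^c}$ is then a centered isotropic Gaussian vector. Its dimension is at least $p-s-1$, and each coordinate has variance $\|z\|^2/p$. Its norm is less than $\eps\|z\|$ with probability at most $(C\eps)^{p-s-1}$. Since $\kappa<1$, the union bound over $I$ is summable when $\eps$ is small.\qed

\end{document}
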